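\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\fX}{\mathfrak X}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\sS}{\mathsf S}
\newcommand{\sW}{\mathsf W}
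\newcommand{\eps}{\varepsilon}
\newcommand{\vfi}{\varphi}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Exponential decay of correlations for typical flows]
{Exponential decay of correlations for typical hyperbolic and singular flows}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Among $C^\infty$ vector fields with a sectional-hyperbolic attracting set, an open and dense subset has exponential decay of correlations for every ergodic physical measure. Among $C^\infty$ Axiom~A vector fields without cycles, an open and dense subset has exponential decay for every H\"older equilibrium state on every nontrivial basic set. Nothing is assumed on the dimension or on the regularity of the invariant foliations. Both results come from a criterion for flows that have an inducing scheme with exponential tails. For a generic vector field, every nontrivial scheme satisfies the criterion.
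\end{abstract}

\keywords{exponential decay of correlations, sectional-hyperbolic attractor, Axiom A flow, inducing scheme, jets of stable manifolds}
\subjclass[2020]{37A25, 37D30, 37D20, 37C20}

\maketitle
\tableofcontents

\section{Introduction}

For diffeomorphisms, hyperbolicity is enough to produce fast mixing. H\"older equilibrium states on a mixing basic set have exponential decay of correlations, and Young~\cite{Y98} obtained the same rate for aperiodic maps that admit an inducing scheme with exponential tails. Neither statement is true for flows, because hyperbolicity says nothing about the flow direction. Ruelle~\cite{Ru} and Pollicott~\cite{Po} found mixing Axiom~A flows with slow decay. The problem raised by Bowen and Ruelle~\cite{BR} thus became a problem about typical flows.

\begin{question}\label{q:typical}
Is exponential decay of correlations typical for hyperbolic flows, and for flows with Lorenz-like attractors?
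\end{question}

Dolgopyat conjectured that it holds on an open and dense set of Axiom~A flows; see \cite{D1,D2}. Ara\'ujo and Varandas~\cite{AV} constructed the first open sets of exponentially mixing flows, which consist of geometric Lorenz attractors. They conjectured that smooth sectional-hyperbolic flows in higher dimensions have robust exponential decay \cite[Conjecture~3]{AV}.

The known results fall in two groups. In the first, the rate is exponential but the flow has extra structure. After the work of Chernov~\cite{Ch}, Dolgopyat~\cite{D1} treated Anosov flows with $C^1$ invariant foliations and Liverani~\cite{Li} treated contact Anosov flows. The open sets in \cite{AV,ABuV,AM16,BW,AT}, which include the classical Lorenz attractor, rely on a bunching condition that makes the stable foliation differentiable. Tsujii~\cite{Ts} and Tsujii and Zhang~\cite{TZ} removed this condition for Anosov flows in dimension three.

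In the second group the flow is typical but the rate is only superpolynomial. Field, Melbourne and T\"or\"ok~\cite{FMT} proved this for an open and dense set of Axiom~A flows, and Melbourne~\cite{Me} for typical flows over Young towers. Ara\'ujo and Melbourne~\cite{AM19} obtained it for an open and dense set of singular-hyperbolic attractors with two-dimensional center-unstable bundle. Recently Li and Liu~\cite{LL} obtained it for equilibrium states of large classes of singular flows.

Here we answer Question~\ref{q:typical} positively for $C^\infty$ vector fields in every dimension. We prove a version of Young's theorem for generic flows (Theorem~\ref{thm:A}), the conjecture of Ara\'ujo and Varandas on an open and dense set (Theorem~\ref{thm:B}), and Dolgopyat's conjecture in the $C^\infty$ topology (Theorem~\ref{thm:C}).

Some exceptional set is needed in each of these statements, since a constant suspension of a solenoid is not mixing. Our method uses derivatives of high order and does not cover $C^2$ flows. It also leaves open the strongest reading of the conjecture in~\cite{AV}.

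\begin{question}
Does every smooth sectional-hyperbolic attractor that contains a singularity mix exponentially?
\end{question}

Section~\ref{sec:setting} contains the statements. The criterion is formulated in Section~\ref{sec:jets} and proved in Sections~\ref{sec:cancel} and~\ref{sec:decay}. In Section~\ref{sec:generic} we show that it is typically satisfied, and in Section~\ref{sec:schemes} we build the inducing schemes needed for Theorems~\ref{thm:B} and~\ref{thm:C}.

\section{Setting and statement of results}\label{sec:setting}

Let $M$ be a closed Riemannian manifold and $\fX^\infty(M)$ the space of smooth vector fields with the $C^\infty$ topology. We write $X_t$ for the flow of $X$ and fix $L\ge1$ with $\|DX_t\|\le e^{L|t|}$. An invariant probability $\mu$ has \emph{exponential decay of correlations} if for each $\alpha\in(0,1]$ there are $C,\kappa>0$ such that
\[
\Big|\int\vfi\cdot(\psi\circ X_t)\,d\mu-\int\vfi\,d\mu\int\psi\,d\mu\Big|\le Ce^{-\kappa t}\|\vfi\|_{C^\alpha}\|\psi\|_{C^\alpha}
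\]
for all $t\ge0$ and $\vfi,\psi\in C^\alpha(M)$. The values of $C$ and $\kappa$ may change from line to line.

\subsection{Inducing schemes}

Let $\Sigma$ be a smooth cross-section, identified with a product $I^u\times I^s$ of closed unit balls of dimensions $d_u,d_s\ge1$, with the norm $\max(|x|,|y|)$. A \emph{branch} $a$ of \emph{length} $|a|\ge2$ consists of smooth maps $(A_a,B_a):\Sigma\to\frac34\Sigma$ and $\tau_a:\Sigma\to[|a|-1,|a|+1]$ such that
\begin{equation}\label{eq:cross}
X_{\tau_a(x,y)}\big(A_a(x,y),y\big)=\big(x,B_a(x,y)\big).
\end{equation}
This is a Poincar\'e map written in Shilnikov's cross form.

\begin{definition}\label{def:scheme}
An \emph{inducing scheme} with rate $c_0>0$ is an at most countable family of branches, with weights $\pi_a>0$ of sum $1$, such that
\begin{enumerate}
\item $\|D(A_a,B_a)\|\le\frac18$, and the derivatives of each order $k\ge1$ of $(A_a,B_a,\tau_a)$ are bounded independently of $a$;
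\item $\|\partial_xA_a\|$, $\|\partial_yB_a\|$ and $\|\partial_x\partial_y\tau_a\|$ are at most $\frac18e^{-c_0|a|}$;
\item $\sum_a\pi_ae^{\sigma|a|}<\infty$ for some $\sigma>0$.
\end{enumerate}
\end{definition}

The branches may overlap, and they may pass arbitrarily close to singularities. We regard them as letters. A \emph{past} $p=\cdots p_{-2}p_{-1}$ and a \emph{future} $q=q_0q_1\cdots$ are sequences of independent letters with law $(\pi_a)$. We write $\EE$ for expectation and $\bar\tau=\EE|q_0|$. By (1), a unique point $z(p,q)\in\Sigma$ has an orbit that follows these branches. Let $\tau(p,q)$ be its flight time along $q_0$. The measure \emph{carried by the scheme} is the ergodic invariant probability given by
\begin{equation}\label{eq:mu}
\int\vfi\,d\mu=\frac1{\EE\tau}\,\EE\int_0^{\tau(p,q)}\vfi\big(X_tz(p,q)\big)\,dt .
\end{equation}
Because overlaps are allowed, constant weights are enough to represent physical measures and Gibbs measures; see Lemma~\ref{le:removal}.

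\subsection{Sectional-hyperbolic sets and basic sets}

A compact invariant set $\Lambda$ is \emph{sectional-hyperbolic} if its singularities are hyperbolic and there is a dominated splitting $T_\Lambda M=E^s\oplus E^{cu}$, with $\dim E^s\ge1$ and $\dim E^{cu}\ge2$, such that $E^s$ is uniformly contracted and the area of every $2$-plane in $E^{cu}$ is uniformly expanded. It is \emph{attracting} if it is the maximal invariant set of a trapping region. These properties persist under perturbation. An invariant probability is \emph{physical} if its basin has positive volume.

A \emph{nontrivial basic set} is a locally maximal transitive hyperbolic set that is not a single orbit. It need not be attracting. It has a continuation for all nearby vector fields.

\subsection{Statement of results}

\begin{maintheorem}\label{thm:A}
There is a residual set $\cR\subset\fX^\infty(M)$ with the following property. For $X\in\cR$, every measure carried by an inducing scheme either is supported on a periodic orbit or has exponential decay of correlations.
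\end{maintheorem}

\begin{maintheorem}\label{thm:B}
Let $\cV\subset\fX^\infty(M)$ be an open set of vector fields with a common trapping region whose maximal invariant set is sectional-hyperbolic. For all vector fields in an open and dense subset of $\cV$, every ergodic physical measure on this attracting set has exponential decay of correlations.
\end{maintheorem}

\begin{maintheorem}\label{thm:C}
Let $\Lambda$ be a nontrivial basic set of $X\in\fX^\infty(M)$. For all vector fields in an open and dense subset of a neighborhood of $X$, the equilibrium state of every H\"older potential on the continuation of $\Lambda$ has exponential decay of correlations.
\end{maintheorem}

By $\Omega$-stability, the last conclusion holds on all nontrivial basic sets at once, for an open and dense set of Axiom~A vector fields without cycles.

\subsection{Strategy of the proof}

We never pass to a smooth quotient along stable leaves. Instead we record, at each point of an unstable leaf, the $m$-jet of the strong stable manifold through that point. This follows the idea of the templates of \cite{Ts,TZ}. The jets form a fractal set in a finite-dimensional space, on which the inverse branches act by smooth contractions. Up to a negligible error, the temporal distance between two nearby unstable leaves is a smooth function on this space. Our criterion asks that the fractal set lie in no smooth hypersurface.

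Under this condition we show that oscillatory integrals over the fractal set are small for all but a sparse set of phases. Khalil~\cite{Kh} proved an estimate of this kind for linear phases and non-concentrated measures, and applied it to exponential mixing. Dyatlov and Jin~\cite{DJ} obtained related estimates by Dolgopyat's method. Our contractions are neither conformal nor linear, and the main new step, Lemma~\ref{le:distortion}, is a substitute for bounded distortion. It is combined with a martingale form of Dolgopyat's cancellation and a count of Erd\H os--Kahane type (see \cite{PSS}).

The criterion can be checked on finitely many homoclinic orbits, which is why it is open and dense. Homoclinic orbits are used for a similar purpose in \cite{FMT}. The inducing schemes are built from hyperbolic times, as in \cite{ABV,Go}. The reduction to independent letters is in the spirit of Korepanov~\cite{Ko}.

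\section{The jets of the stable leaves}\label{sec:jets}

We fix a scheme whose measure $\mu$ is not supported on a periodic orbit, and put $c=c_0/8$. We often use interpolation: if a family of functions is bounded in every $C^k$, then its members of size $\eps$ in $C^0$ have size $O(\eps^\theta)$ in $C^k$, for each $k$ and each $\theta<1$.

\subsection{Compositions of branches}

For a word $w=a_1\cdots a_n$ let $|w|=\sum|a_j|$. Put $x_n=x$ and $y_0=y$, and solve
\[
(x_{j-1},y_j)=(A_{a_j},B_{a_j})(x_j,y_{j-1}),\qquad1\le j\le n .
\]
Then \eqref{eq:cross} holds for $A_w=x_0$, $B_w=y_n$ and $\tau_w=\sum_j\tau_{a_j}(x_j,y_{j-1})\in[\frac12|w|,\frac32|w|]$.

\begin{lemma}\label{le:words}
We have $\|D(A_w,B_w)\|\le\frac18$ and, for each $k$,
\[
\|(A_w,B_w,D\tau_w)\|_{C^k}\le C_k,\qquad
\|(\partial_xA_w,\partial_yB_w,\partial_x\partial_y\tau_w)\|_{C^k}\le C_ke^{-2c|w|}.
\]
\end{lemma}

\begin{proof}
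The system is a $\frac18$-contraction in the sup norm. This gives the solution and the first bound. Its linearization also contracts the sup norm with weights $2^{-j}+2^{j-n}$. By induction on $k\ge1$, the $k$-th derivatives of $(x_j,y_j)$ are therefore at most $C_k(2^{-j}+2^{j-n})$. Summation over $j$ gives the second bound.

The first bound, applied to $a_1\cdots a_{j-1}$, gives $\|\partial_xy_{j-1}\|\le\|\partial_xx_{j-1}\|$. Hence $\|\partial_xx_{j-1}\|\le e^{-c_0|a_j|}\|\partial_xx_j\|$. In the same way $\|\partial_yx_j\|\le\|\partial_yy_j\|\le e^{-c_0|a_j|}\|\partial_yy_{j-1}\|$. So $\partial_xA_w$ and $\partial_yB_w$ are at most $e^{-c_0|w|}$.

Now consider the $j$-th summand of $\tau_w$, up to an error $O(e^{-c_0|w|/3})$. If $|a_1\cdots a_{j-1}|\ge|w|/3$, it does not depend on $y$. If $|a_{j+1}\cdots a_n|\ge|w|/3$, it does not depend on $x$. Otherwise $|a_j|\ge|w|/3$, and it is a function of $x_j$ plus a function of $y_{j-1}$, where $x_j$ does not depend on $y$ and $y_{j-1}$ does not depend on $x$. Thus $\tau_w$ is within $Cne^{-c_0|w|/3}$ of $\tau_w(x,0)+\tau_w(0,y)-\tau_w(0,0)$. Interpolation completes the proof.
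\end{proof}

To \emph{pass to a power} means to take as new letters the words with a fixed number of letters. This keeps $\mu$, $c$, the exponential tail and Lemma~\ref{le:words}, and makes all letters as long as we wish.

\subsection{Stable and unstable leaves}

Let $w$ run over the final words of $p$ in the first line below, and over the initial words of $q$ in the second:
\begin{align*}
U_p&=\lim B_w(\cdot,0),& t^u_p&=\lim\big(\tau_w(\cdot,0)-\tau_w(0,0)\big),\\
S_q&=\lim A_w(0,\cdot),& t^s_q&=\lim\big(\tau_w(0,\cdot)-\tau_w(0,0)\big).
\end{align*}
By Lemma~\ref{le:words} these functions are bounded in every $C^k$, and $w$ determines them up to $O(e^{-c|w|})$ in every $C^k$. The sets $\{X_{-t^u_p(x)}(x,U_p(x))\}$ and $\{X_{t^s_q(y)}(S_q(y),y)\}$ are the \emph{strong unstable disc} of $p$ and the \emph{strong stable disc} of $q$. The graphs of $U_p$ and $S_q$ meet at $z(p,q)=(x,y)$. We put
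\[
\hat z(p,q)=X_{-t^u_p(x)}z(p,q),\qquad\Phi(p,q)=t^u_p(x)+t^s_q(y).
\]
So $\Phi$ is the time needed to flow from the first disc to the second.

Along $w$, a part of the disc of $p$ is carried onto the disc of $pw$ in a constant time $r(p,w)=\tau_w+O(1)$. Likewise, the disc of $wq$ is carried into the disc of $q$ in a constant time $r'(w,q)$. Hence
\begin{equation}\label{eq:r}
X_{r(p,w)}\hat z(p,wq)=\hat z(pw,q),\qquad r(p,w)+\Phi(pw,q)=\Phi(p,wq)+r'(w,q).
\end{equation}
After passing to a power, $1\le r(p,a)\le2|a|$. Formula \eqref{eq:mu} remains valid with $\hat z$ and $r(p,q_0)$ in place of $z$ and $\tau$.

\begin{lemma}\label{le:sep}
After passing to a power, there are letters $a_1,a_2$ that define distinct periodic orbits and such that the graphs of $U_{pa_1w}$ and $U_{p'a_2w}$ are at distance at least $C^{-1}e^{-2L|w|}$, for all $p,p',w$.
\end{lemma}

\begin{proof}
Periodic sequences are dense, so two words define distinct periodic orbits $\gamma_1,\gamma_2$. Let $a_1,a_2$ be high powers of these words, with the same number of letters. The oscillation of $\tau_w$ is bounded. So there is $t_0$, independent of $p,p',w$, such that $X_{-\tau_w(0,0)-t_0}$ maps the $i$-th graph to within $\frac13\dist(\gamma_1,\gamma_2)$ of $\gamma_i$. This map has Lipschitz constant at most $Ce^{2L|w|}$.
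\end{proof}

\subsection{The action on jets}

Fix $m\ge1$. Let $\cU$ be the closure of $\{U_p\}$ in $C^\infty$, a compact set. For $U\in\cU$, let $Uw\in\cU$ be its graph transform along $w$.

Let $\cJ$ be the compact convex set of triples $\zeta=(x,\sigma,\theta)$ of the following kind. The point $x$ has norm at most $\frac78$. The maps $\sigma:\RR^{d_s}\to\RR^{d_u}$ and $\theta:\RR^{d_s}\to\RR$ are polynomials of degree at most $m$ without constant term, their coefficients are bounded by a large fixed constant, and $\|D\sigma(0)\|\le1$. Given $U\in\cU$, we identify $\zeta$ with the $m$-jet at $u=0$ of the disc
\[
u\mapsto X_{\theta(u)}\big(x+\sigma(u),\,U(x)+u\big).
\]
Let $\iota_U(q)\in\operatorname{int}\cJ$ be the jet of the strong stable disc of $q$, after this disc has been moved by the flow so as to meet the graph of $U$. It is continuous in $U$, uniformly in $q$. Let $\cK_U$ be the closure of the image of $\iota_U$, which is also the support of its law.

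Pulling discs back along $w$ sends jets over $Uw$ to jets over $U$. This defines maps $h_{U,w}$ such that
\[
\iota_U(wq)=h_{U,w}(\iota_{Uw}(q)),\qquad h_{U,vw}=h_{U,v}\circ h_{Uv,w}.
\]
For functions on $\cJ$ we use the seminorms
\[
\|f\|_K=\max_{1\le k\le K}\sup_{\cJ}\|D^kf\|,\qquad[f]_{N,\zeta}=\max_{1\le k\le N}\|D^kf(\zeta)\| .
\]

\begin{lemma}\label{le:jets}
If $|w|$ is large, then $h=h_{U,w}$ maps $\cJ$ into itself. There are constants $C_K,L_N\ge1$, independent of $U$ and $w$, such that for $1\le N<K$ and $\zeta\in\cJ$,
\begin{align}
\|f\circ h\|_K&\le C_Ke^{-c|w|}\|f\|_K,\label{eq:Ja}\\
\|f\circ h\|_K&\le C_K\big([f]_{N,h(\zeta)}+e^{-cN|w|}\|f\|_K\big),\label{eq:Jb}\\
[f]_{N,h(\zeta)}&\le e^{L_N|w|}[f\circ h]_{N,\zeta}.\label{eq:Jc}
\end{align}
\end{lemma}

\begin{proof}
Let $y_0$ solve $y_0=U(A_w(x,y_0))$. For $y$ near $y_0$, let $u=u(y)$ solve $(Uw)(x)+u=B_w(x+\sigma(u),y)$. Then $h(\zeta)$ is the $m$-jet at $y_0$ of
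\[
y\mapsto\big(A_w(x+\sigma(u),y),\ \theta(u)+\tau_w(x+\sigma(u),y)\big),
\]
with the second component taken modulo constants. By Lemma~\ref{le:words} and the implicit function theorem, $h$ is bounded in every $C^k$.

The derivatives of $u$, and the oscillation of $y_0$, are $O(e^{-2c|w|})$. So, up to this error, $h(\zeta)$ is the jet of $(A_w(0,\cdot),\tau_w(0,\cdot))$ at a point that does not depend on $\zeta$. It follows that $h(\cJ)\subset\cJ$ and, by interpolation, that $\|Dh\|_{C^k}\le C_ke^{-c|w|}$.

In the chain rule for $f\circ h$, the term $D^if$ is multiplied by $i$ derivatives of $h$. This gives \eqref{eq:Ja}. It also gives \eqref{eq:Jb}, since Taylor's formula bounds $D^if$ on $h(\cJ)$ by $C[f]_{N,h(\zeta)}+Ce^{-c(N+1-i)|w|}\|f\|_K$ for $i\le N$.

Finally, the Poincar\'e map of $w$, its inverse and its flight time have derivatives of any fixed order bounded by $e^{C|w|}$. The local inverse of $h$ is the forward action of these maps on jets, and the image discs have slope at most $1$. So it obeys bounds of the same form, and \eqref{eq:Jc} follows.
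\end{proof}

Once $K$ is chosen, we may pass to a power so that $C_Ke^{-c|a|}\le\frac12$ for every letter. Then, for $h=h_{U,a}$,
\begin{gather}
\|f\circ h\|_K\le\tfrac12\|f\|_K,\label{eq:half}\\
[f]_{N,h(\zeta)}\le e^{-cN|a|}\|f\|_K\quad\Longrightarrow\quad\|f\circ h\|_K\le e^{-c(N-1)|a|}\|f\|_K.\label{eq:steep}
\end{gather}

\subsection{The criterion}

\begin{definition}\label{def:nondeg}
The scheme is \emph{$m$-nondegenerate} if there is $K_0$ such that, for each $U\in\cU$, every $f\in C^{K_0}(\cJ)$ that vanishes on $\cK_U$ satisfies $Df=0$ on $\cK_U$.
\end{definition}

By induction, a function of class $C^{K_0+N}$ that is constant on $\cK_U$ then has $[f]_{N,\zeta}=0$ for all $\zeta\in\cK_U$.

\begin{theorem}\label{thm:criterion}
If the scheme is $m$-nondegenerate for some $m\ge64L/c$, then $\mu$ has exponential decay of correlations.
\end{theorem}

We assume this hypothesis in the next two sections.

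\section{Cancellation at high frequencies}\label{sec:cancel}

This section is devoted to the following estimate.

\begin{proposition}\label{pr:cancel}
There is $\kappa>0$ such that, for all large $|b|$ and all measurable $g$ with $|g|\le1$,
\[
\EE_p\big|\EE_q\,g(q)e^{ib\Phi(p,q)}\big|^2\le|b|^{-\kappa}.
\]
\end{proposition}

Given $U\in\cU$ and $q$, we write
\[
q^j=q_0\cdots q_{j-1},\qquad h_j=h_{U,q^j},\qquad U_j=Uq^j,\qquad\zeta_j=\iota_{U_j}(q_jq_{j+1}\cdots).
\]
Then $h_j(\zeta_j)=\zeta_0$, and the law of $\zeta_j$ given $q^j$ is the law of $\iota_{U_j}$.

An event depending on $n$ is \emph{rare} if its probability is at most $Ce^{-\kappa n}$, uniformly in $U$. For each $\eps>0$ there is $\eps'>0$ such that, outside a rare event,
\begin{equation}\label{eq:ui}
\sum_{j\in J}|q_j|\le\eps n\quad\text{for all }J\subset[0,n)\text{ with }\#J\le\eps'n .
\end{equation}
Indeed, the sum is at most $R\,\#J+\sum_{j<n}|q_j|1_{|q_j|>R}$, and Cram\'er's bound applies to the last term with $R$ large.

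\subsection{Hypersurfaces have zero measure}

\begin{lemma}\label{le:null}
There is $K_1$ such that, for all $U\in\cU$ and $f\in C^{K_1}(\cJ)$, the event $\{f(\zeta_0)=0,\ Df(\zeta_0)\ne0\}$ has probability zero.
\end{lemma}

\begin{proof}
Choose $N$ with $c(N-1)>2L_1$, put $K_1=K_0+N+1$, and pass to a power adapted to $K=K_1$. Suppose that the event has positive probability. Take a typical $q$ in it and let $f_j=f\circ h_j$. By martingale convergence, the probability that $f_j\circ\iota_{U_j}=0$ tends to $1$. By \eqref{eq:Jc}, $\|f_j\|_K\ge C^{-1}e^{-L_1|q^j|}$.

We claim that $[f_j]_{N,\zeta_j}/\|f_j\|_K$ does not tend to zero. Choose $R$ so that the letters of length at most $R$ make up more than half of $|q^j|$ for large $j$. If the ratio tended to zero, \eqref{eq:steep} would eventually apply at all these letters. With \eqref{eq:half}, this would give $\|f_j\|_K\le Ce^{-c(N-1)|q^j|/2}$, against the lower bound.

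So there is a subsequence along which $U_j\to U'$, $\zeta_j\to\zeta\in\cK_{U'}$ and $f_j/\|f_j\|_K\to f'$ in $C^{K-1}$, with $[f']_{N,\zeta}>0$. But $f'\circ\iota_{U'}=0$ almost surely, so $f'$ vanishes on $\cK_{U'}$. This contradicts nondegeneracy.
\end{proof}

\subsection{Distortion of polynomials}

Let $V$ be the space of polynomials of degree at most $d$ on $\cJ$, modulo constants, and let $N_0=\dim V\ge d$. For $K>N_0$ we have two norms on $V$,
\[
\sS_j(f)=\|f\circ h_j\|_K\quad\text{and}\quad\sW_j(f)=[f\circ h_j]_{N_0,\zeta_j}\le\sS_j(f).
\]
The second cannot drop abruptly. Indeed, by \eqref{eq:Jc},
\begin{equation}\label{eq:W}
\sW_j\le e^{L_{N_0}|q_j|}\sW_{j+1}.
\end{equation}

\begin{lemma}\label{le:distortion}
Given $d$, there is $K>N_0$ such that the following holds after passing to a power. For each $\eps>0$ there is $Q$ such that, outside a rare event, $\sS_j\le Q\sW_j$ for all but $\eps n$ of the times $j<n$.
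\end{lemma}

\begin{proof}
Choose $N>N_0$ with $c(N-1)\ge N_0L_{N_0}+\log N_0+1$. Put $K=K_1+N+1$ and pass to a power adapted to $K$.

\emph{Step 1: a Wronskian argument.} Let $f_1,\dots,f_{N_0}\in C^{K-1}(\cJ)$. We show that, almost surely, every linear combination $f$ with $[f]_{N_0,\zeta_0}=0$ has $[f]_{N,\zeta_0}=0$.

Let $r_k(\zeta)$ be the dimension of the span of the vectors $v_\alpha(\zeta)=(\partial^\alpha f_i(\zeta))_i\in\RR^{N_0}$ with $1\le|\alpha|\le k$, and let $r_0=0$. Let $k\le N-2$. The set $\{r_k=r_{k+1}\}$ is a countable union of pieces, on each of which a fixed family of vectors $v_\beta$, $|\beta|\le k$, is a basis of this span. On such a piece $v_\alpha=\sum_\beta c_{\alpha\beta}v_\beta$ for $|\alpha|\le k+1$. By Cramer's rule, the $c_{\alpha\beta}$ are locally restrictions of $C^{K_1}$ functions. By Lemma~\ref{le:null} we may differentiate these identities at almost every point of the piece, and we find $r_{k+2}=r_{k+1}$ there. At each point $r_k=r_{k+1}$ for some $k\le N_0$. Hence $r_{N_0}=r_N$ almost surely, as required.

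This statement has a uniform version. Given $\beta,\eps_1>0$, there is $\delta>0$ such that, whenever $U\in\cU$ and $\|f_i\|_K\le1$, the following event has probability at most $\eps_1$:
\[
\text{some $f=\textstyle\sum t_if_i$ with $|t_i|\le1$ has $[f]_{N_0,\zeta_0}\le2\delta$ and $[f]_{N,\zeta_0}\ge\beta/2$.}
\]
Otherwise take counterexamples with $\delta\to0$, such that $U$ converges and the $f_i$ converge in $C^{K-1}$. The upper limit of the events has probability at least $\eps_1$, which contradicts what we have just proved.

\emph{Step 2: ordinary times.} Take $R$ large and $\eps_1$ small, and let $\delta$ correspond to $\beta=e^{-cNR}$. Call $j$ \emph{ordinary} if $|q_j|\le R$ and
\[
[f\circ h_j]_{N,\zeta_j}\le\beta\quad\text{for all $f\in V$ with $\sS_j(f)=1$ and $\sW_j(f)\le\delta$.}
\]
Given $q^j$, apply Step 1 to $U_j$ and an Auerbach basis of $(V\circ h_j,\|\cdot\|_K)$. The next $\ell$ letters determine $\zeta_j$ up to $O(2^{-\ell})$. So, for a fixed large $\ell$, the failure of the displayed condition is contained in an event that depends on $q^{j+\ell}$ only and has probability at most $\eps_1$ given $q^j$. We apply Azuma's inequality in each residue class modulo $\ell$. Outside a rare event, the proportion of times $j<n$ that are not ordinary is then as small as we wish. By \eqref{eq:ui}, the same holds for $\frac1n\sum|q_j|$, the sum being taken over these times.

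\emph{Step 3: drift of volumes.} Let
\[
\rho_j=\log\frac{\vol\{\sW_j\le1\}}{\vol\{\sS_j\le1\}}\ge0 .
\]
Then $\rho_0$ is uniformly bounded. By \eqref{eq:half} and \eqref{eq:W}, $\rho_{j+1}\le\rho_j+N_0L_{N_0}|q_j|$. We use an elementary fact: a symmetric convex set that contains the unit ball of a norm on $V$, and a vector of norm $t$, has at least $t/N_0$ times the volume of the ball.

Suppose that $j$ is ordinary and $\rho_j>N_0\log(1/\delta)$. Then some $f\in V$ has $\sS_j(f)=1$ and $\sW_j(f)\le\delta$. By \eqref{eq:steep}, $\sS_{j+1}(f)\le e^{-c(N-1)|q_j|}$. The elementary fact and the choice of $N$ give $\rho_{j+1}\le\rho_j-1$.

Hence, for a large constant $H$, the numbers $y_j=(\rho_j-H)^+$ satisfy $y_0=0$, and $y_{j+1}\le(y_j-1)^+$ at ordinary times. At other times they increase by at most $N_0L_{N_0}|q_j|$. So the number of ordinary $j<n$ with $y_j\ge1$ is at most $N_0L_{N_0}\sum|q_j|$, summed over the times that are not ordinary. By Step 2, $\rho_j\le H+1$ for all but $\eps n$ times. At these times the elementary fact gives $\sS_j\le N_0e^{H+1}\sW_j$.
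\end{proof}

\subsection{Few phases escape cancellation}

\begin{proposition}\label{pr:flat}
For each $\eta\in(0,1)$ there are $K$ and $\kappa>0$ such that the following holds for large $b$. Let $\lambda$ be a measure of mass at most $1$ on the real functions $G$ with $\|G\|_K\le b^2$. Suppose that
\begin{equation}\label{eq:frost}
\lambda\{G:\|DG(\zeta)-\omega\|\le b^\eta\}\le b^{-\eta}\quad\text{for all $\zeta\in\cJ$ and all covectors $\omega$.}
\end{equation}
Then, for all $U\in\cU$ and $|g|\le1$,
\[
\int\big|\EE_q\,g(q)e^{iG(\iota_U(q))}\big|^2\,d\lambda(G)\le b^{-\kappa}.
\]
\end{proposition}

\begin{proof}
Take $d\ge12L_1/(c\eta)$. Take $K$ and the power from Lemma~\ref{le:distortion}; passing to a power does not alter the statement. Put
\[
n=\lceil3\log_2b\rceil,\qquad j_0=\Big\lceil\frac{\eta\log b}{2L_1\bar\tau}\Big\rceil .
\]

\emph{Step 1: flat times.} For each $G$ let
\[
Z_j=\EE\big[g\,e^{iG\circ\iota_U}\mid q^j\big],\qquad
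\cE_j=\sum_{k\ge0}2^{-k-1}\EE\big[|Z_{j+k}|^2\mid q^j\big].
\]
Then $|Z_j|^2\le\cE_j\le1$ and $\EE[\cE_{j+1}\mid q^j]=2\cE_j-|Z_j|^2$. For a small $\xi>0$, call $j$ \emph{flat} for $G$ if $\cE_j<(1+\xi)|Z_j|^2$. This property depends on $q^j$ only. We always have $\EE[\cE_{j+1}\mid q^j]\ge\cE_j$, and we gain a factor $1+\xi/2$ when $j$ is not flat. Therefore
\begin{equation}\label{eq:submart}
|Z_0|^2\le\EE_q\,(1+\xi/2)^{-\#\{j<n\,:\ j\text{ is not flat for }G\}}.
\end{equation}

\emph{Step 2: a gap between phases with a common flat time.} Let $\varrho_0=1/\diam\cJ$. We claim that for each $\delta>0$ there is $\xi>0$ with this property:
\begin{equation}\label{eq:gap}
\begin{gathered}
\text{if $j$ is flat for $G$ and $G'$, and $f=(G'-G)\circ h_j$ has $\|f\|_K\le\varrho_0$,}\\
\text{then $[f]_{N_0,\zeta_j}\le\delta$.}
\end{gathered}
\end{equation}
By conditioning on $q^j$ we may assume that $j=0$. Let $Z_k,Z_k'$ be the two martingales. By symmetry we may assume that $|Z_0'|\le|Z_0|$. Flatness gives $Z_0\ne0$ and
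\[
\|Z_k-Z_0\|_{L^2},\ \|Z'_k-Z'_0\|_{L^2}\le(2^{k+1}\xi)^{1/2}|Z_0| .
\]
Let $\Omega=e^{if\circ\iota_U}$ and $\Omega_k=\EE[\Omega\mid q^k]$. By \eqref{eq:half}, $|\Omega-\Omega_k|\le2^{-k}$. Orthogonality of martingale differences gives
\[
Z_k'=\Omega_kZ_k+\sum_{l>k}\EE\big[(\Omega_l-\Omega_{l-1})(Z_l-Z_{l-1})\mid q^k\big].
\]
Hence $\|\Omega-Z'_0/Z_0\|_{L^2}\le C(2^k\xi)^{1/2}+2^{-k}$ for every $k$.

If the claim were false, we could let $\xi\to0$ and take limits of $U$, $\zeta_0$ and $f$ modulo constants. We would obtain $f\in C^{K-1}$ such that $e^{if}$ is constant on some $\cK_{U'}$, and $[f]_{N_0,\zeta}\ge\delta$ at some $\zeta\in\cK_{U'}$. Since $\osc f\le1$, the function $f$ itself would be constant on $\cK_{U'}$. This contradicts nondegeneracy.

\emph{Step 3: counting.} Let $\eps>0$ be small. Take $\eps'$ as in \eqref{eq:ui}, and so small that $[0,n)$ has at most $e^{\eps n}$ subsets with at most $\eps'n$ elements. By Lemma~\ref{le:distortion} there are $Q$ and $R$ such that, outside a rare event,
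\begin{itemize}
\item \eqref{eq:ui} holds, and $\frac14\eta\log b\le L_1|q^{j_0}|\le\eta\log b$;
\item all but $\eps'n/2$ of the times $j<n$ satisfy $\sS_j\le Q\sW_j$ and $|q_j|\le R$.
\end{itemize}
Put $\varrho=\varrho_0/(2Qe^{L_{N_0}R})<1$, and let $\xi$ be given by \eqref{eq:gap} for $\delta=\varrho/2$.

Fix $q$ outside the rare event. Let $P_G\in V$ be the Taylor polynomial of $G$ of degree $d$ at $\zeta_0$. By \eqref{eq:Jb} and the choice of $d$,
\begin{equation}\label{eq:taylor}
\|(G-P_G)\circ h_j\|_K\le C/b\quad\text{for }j\ge j_0 .
\end{equation}
Let $J\subset[0,n)$ have at most $\eps'n$ elements and contain the exceptional times of the second item. Let $\cG_J$ be the set of those $G$ for which every $j\in[0,n)\setminus J$ is flat. We measure distances in $\cG_J$ at time $j$ by $\sW_j(P_G-P_{G'})$. For $j$ decreasing from $n$ to $j_0$, we partition $\cG_J$ into classes of diameter at most $\varrho$ at time $j$.

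At time $n$ one class suffices, by \eqref{eq:half}. Consider a class at time $j+1$. If $j\in J$, then by \eqref{eq:W} it splits into at most $(5e^{L_{N_0}|q_j|})^{N_0}$ classes at time $j$. If $j\notin J$, any two of its members satisfy $\sS_j(P_G-P_{G'})\le\varrho_0/2$. Then \eqref{eq:taylor} and \eqref{eq:gap} give $\sW_j(P_G-P_{G'})\le\varrho$, so the class need not be split.

We end with at most $e^{C\eps n}$ classes, where $C$ does not depend on $\eps$. By \eqref{eq:Jc}, two members of a final class satisfy $\|DG(\zeta_0)-DG'(\zeta_0)\|\le b^\eta$. Now use \eqref{eq:frost} and sum over $J$. The functions $G$ with at most $\eps'n/2$ times that are not flat have measure at most $e^{(C+1)\eps n}b^{-\eta}$. This is at most $b^{-\eta/2}$ if $\eps$ is small. By \eqref{eq:submart} and Fubini's theorem,
\[
\int|Z_0|^2\,d\lambda\le Ce^{-\kappa n}+b^{-\eta/2}+(1+\xi/2)^{-\eps'n/2}.\qedhere
\]
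\end{proof}

\subsection{Proof of Proposition~\ref{pr:cancel}}

We may assume that $b>0$. Let $k=\lfloor\log b/(16L\bar\tau)\rfloor$. We keep only the pasts whose last $k$ letters have total length at least $k\bar\tau/2$, and whose last $2k$ letters have total length at most $4k\bar\tau$. The other pasts have probability $O(b^{-\kappa})$. We condition on the word $v$ formed by the last $k$ letters, and put $U=U_{p_*}$ for one past $p_*$ that ends in $v$.

Let $p$ end in $v$ and let $\zeta=(x,\sigma,\theta)\in\cJ$. The equation $U(x)+u=U_p(x+\sigma(u))$ has a unique small solution $u_p=u_p(x,\sigma)=O(e^{-c|v|})$. Put
\[
G_p(\zeta)=t^u_p\big(x+\sigma(u_p)\big)+\theta(u_p).
\]
These functions are bounded in every $C^K$. Replacing $S_q$ and $t^s_q$ by their Taylor polynomials of degree $m$, we obtain
\[
\Phi(p,q)=G_p(\iota_U(q))+\Phi_v(q)+O(e^{-cm|v|}),
\]
where $\Phi_v$ does not depend on $p$. The error is $O(b^{-2})$, because $m\ge64L/c$. The factor $e^{ib\Phi_v}$ can be absorbed in $g$. So it remains to check \eqref{eq:frost} for the conditional law of $bG_p$, restricted to the pasts we have kept.

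The derivative of $G_p$ with respect to the linear part of $\theta$ is $u_p$. Suppose that $p$ ends in $a_1w$ and $p'$ ends in $a_2w$, where $w$ has fewer than $2k$ letters. Then $2L|w|\le\frac12\log b$. The parameters $u_p$ and $u_{p'}$ give points on the graphs of $U_p$ and $U_{p'}$. So Lemma~\ref{le:sep} yields
\[
b\,\|DG_p(\zeta)-DG_{p'}(\zeta)\|\ge C^{-1}b^{1/2}.
\]
Thus a set of pasts on which $bDG_p(\zeta)$ stays in a ball of radius $b^{1/4}$ contains no such pair. Reveal the $k$ letters before $v$ one at a time. At each step, one of $a_1,a_2$ is forbidden in that set. So its conditional probability is at most $(1-\min(\pi_{a_1},\pi_{a_2}))^k$. This gives \eqref{eq:frost} for some $\eta\in(0,\frac14]$, and Proposition~\ref{pr:flat} applies.\qed

\section{Decay of correlations}\label{sec:decay}

We now deduce Theorem~\ref{thm:criterion} by the Laplace transform method of \cite{Po,D1}. It is enough to treat small H\"older exponents $\alpha$.

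\subsection{The twisted operators}

Let $\vartheta=e^{-\alpha c}$. Put $d(p,p')=\vartheta^n$, where $n$ is the number of final letters that $p$ and $p'$ share. Let $\cH$ be the space of Lipschitz functions of the past, and define
\[
\cL_sf(p)=\sum_a\pi_ae^{-sr(p,a)}f(pa).
\]
By \eqref{eq:r}, $|r(p,w)-r(p',w)|\le Cd(p,p')$ for all $w$. By the exponential tail, $\cL_s$ is an analytic family of operators on $\cH$ in a strip $|\Re s|<2\sigma_0$, with $\sigma_0<1$. For $|b|\ge2$ put $\|f\|_{(b)}=\|f\|_\infty+\Lip(f)/|b|$. We have
\begin{equation}\label{eq:LY}
\Lip(\cL_{ib}^nf)\le\vartheta^n\Lip f+C|b|\,\|f\|_\infty,\qquad
\|\cL_s^n\|_{(b)}\le e^{Cn}\ \text{ for }|s-ib|\le\sigma_0 .
\end{equation}

\begin{lemma}\label{le:resolvent}
In some strip $|\Re s|\le\sigma_1$, the operator $(1-\cL_s)^{-1}$ is analytic except for a simple pole at $0$, whose residue takes values in the constant functions. Its norm grows at most polynomially as $|\Im s|\to\infty$.
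\end{lemma}

\begin{proof}
Let $|b|$ be large, $\vartheta^n\le b^{-2}$ and $\|f\|_{(b)}\le1$. If $w$ has $n$ letters, then $f(pw)$ and $b\Phi(pw,q)$ depend on $p$ only by $O(1/|b|)$. So \eqref{eq:r} gives
\[
\cL^n_{ib}f(p)=\EE_q\,g(q)e^{-ib\Phi(p,q)}+O(1/|b|)
\]
for some $g$ with $|g|\le1$. By Proposition~\ref{pr:cancel}, $\EE|\cL_{ib}^nf|\le C|b|^{-\kappa}$. Every $f_1\in\cH$ satisfies $\|\cL^n_{ib}f_1\|_\infty\le\EE|f_1|+\vartheta^n\Lip f_1$. With \eqref{eq:LY}, this gives first $\|\cL_{ib}^{2n}f\|_\infty\le C|b|^{-\kappa}$ and then $\|\cL_{ib}^{3n}\|_{(b)}\le C|b|^{-\kappa}$.

Take $n=\lceil C\log|b|\rceil$, so that this bound holds for all frequencies within $\sigma_0$ of $b$. The function $s\mapsto\log\|\cL_s^{3n}\|_{(b)}$ is subharmonic on the disc $|s-ib|\le\sigma_0$. It is at most $C\log|b|$ on the disc and at most $-\frac\kappa2\log|b|$ on its vertical diameter. Apply the two-constants theorem on each half-disc. We get $\|\cL_s^{3n}\|_{(b)}\le\frac12$ for $|s-ib|\le\sigma_1$, with $\sigma_1$ independent of $b$. This proves the polynomial bound.

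For any fixed real $b$, the operator $\cL^n_{ib}$ is within $C_b\vartheta^n$ of the compact operator obtained by replacing $f(pw)$ with $f(p_*w)$, for a fixed past $p_*$. So $1$ is in the spectrum of $\cL_{ib}$ only if $\cL_{ib}f=f$ for some $f\ne0$. In that case $|f|\le\lim\cL_0^n|f|=\EE|f|$. Hence $|f|$ is constant and $e^{-ibr(p,a)}f(pa)=f(p)$ for all $p,a$. Then $\cL_{ikb}(f^k)=f^k$ for all $k\ge1$, which forces $b=0$ by the first part.

Finally, $1$ is a simple isolated eigenvalue of $\cL_0$, with constant eigenfunction. Its continuation has derivative $-\EE r\ne0$ at $s=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:criterion}}

Let $\|\vfi\|_{C^\alpha},\|\psi\|_{C^\alpha}\le1$, and put $\Psi(p,t)=\EE_q\,\psi(X_t\hat z(p,q))$. This function is $\alpha$-H\"older in $t$, and Lipschitz in $p$ with constant $Ce^{\alpha L|t|}$. By \eqref{eq:r},
\[
\Psi(p,t)=\sum_a\pi_a\Psi\big(pa,t-r(p,a)\big).
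\]
So for small $\Re s>0$ its Laplace transform in $t$ equals $(1-\cL_s)^{-1}g_s$, where
\[
g_s(p)=\sum_a\pi_ae^{-sr(p,a)}\int_{-r(p,a)}^0e^{-st}\Psi(pa,t)\,dt .
\]
If $\alpha$ and $\sigma_1$ are small, $g_s$ is analytic in the strip $|\Re s|\le\sigma_1$, with $\|g_s\|_{\cH}\le C(1+|s|)$.

Convolve $\Psi(p,\cdot)1_{[0,\infty)}$ with a smooth bump of width $\eps$, invert the transform, and move the contour to $\Re s=-\sigma_1$. By Lemma~\ref{le:resolvent} there is a bounded number $\bar\psi$, independent of $p$, such that $\Psi(p,t)=\bar\psi+O(\eps^\alpha+\eps^{-C}e^{-\sigma_1t})$ for $t\ge1$. A suitable choice of $\eps$ gives
\[
\sup_p|\Psi(p,t)-\bar\psi|\le Ce^{-\kappa t}.
\]

By \eqref{eq:mu},
\[
\int\vfi\cdot(\psi\circ X_t)\,d\mu=\frac1{\EE r}\,\EE\int_0^{r(p,q_0)}\vfi(X_u\hat z)\,\psi(X_{t+u}\hat z)\,du .
\]
Let $t$ be large and $k=\lfloor t/(8\bar\tau)\rfloor$. Up to an error $O(e^{\alpha Lu}\vartheta^k)$, the first factor depends only on $p$ and $q^k$. Given $p$ and $q^k$, the second factor has mean $\Psi(pq^k,t+u-r(p,q^k))$. Moreover $r(p,q^k)\le t/2$ outside an event of exponentially small probability. Hence the integral is $\bar\psi\int\vfi\,d\mu+O(e^{-\kappa t})$. The case $\vfi=1$ shows that $\bar\psi=\int\psi\,d\mu$.\qed

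\section{Nondegeneracy is typical}\label{sec:generic}

\subsection{Free configurations}

Fix $m$. For a disc $W$ in a cross-section, let $\cJ(W)$ be the manifold of $m$-jets, at points of $W$, of submanifolds of $M$ whose tangent space is complementary to $TW\oplus\RR X$. If $W$ is the graph of $U$, then $\cJ$ is a region in $\cJ(W)$. Poincar\'e maps act on these manifolds as in Section~\ref{sec:jets}.

Let $\gamma$ be a hyperbolic periodic orbit of saddle type. Let $F$ be a Poincar\'e map of $\gamma$, not necessarily the first return, and let $W$ be the local unstable manifold of its fixed point $z_*$. The map $F^{-1}$ induces an embedding $h:\cJ(W)\to\cJ(W)$. By the graph transform, the jet $\zeta_*$ of the strong stable manifold $W^{ss}(z_*)$ is a hyperbolic sink of $h$ that attracts every point.

A \emph{configuration} consists of $\gamma$, $F$ and transverse homoclinic points $z_1,\dots,z_n\in W$ on distinct orbits. Let $\zeta_i\in\cJ(W)$ be the jet of $W^{ss}(z_i)$. A configuration has a continuation for all nearby vector fields.

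\begin{definition}
The configuration is \emph{$m$-free} if there are a closed coordinate ball $\cB$ that $h$ contracts into its interior, integers $K,\ell,j$ with $h^j(\zeta_i)\in\operatorname{int}\cB$, and constants $C$ and $\varkappa<\min_{\cB}\|(Dh^\ell)^{-1}\|^{-1}$, such that
\begin{equation}\label{eq:free}
\|f\circ\tilde h\|_{C^K(\cB)}\le\varkappa\|f\|_{C^K(\cB)}+C\max_i|f(\tilde\zeta_i)|
\end{equation}
for all $f$, all $\tilde h$ that are $C^\infty$ close to $h^\ell$, and all $\tilde\zeta_i$ close to $h^j(\zeta_i)$.
\end{definition}

This is an open condition on the vector field, and it does not depend on the cross-section.

\begin{lemma}\label{le:dense}
Given $X$, $\gamma$, $F$ and $m$, there is $n_0$ with the following property. For each configuration with $n\ge n_0$ points, the vector fields for which its continuation is $m$-free are dense in a neighborhood of $X$.
\end{lemma}

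\begin{proof}
Choose coordinates and $0<\lambda_1<\lambda<1$ so that $\|Dh\|<\lambda$ and $\|(Dh)^{-1}\|^{-1}>\lambda_1$ near $\zeta_*$. Choose $K$ with $\lambda^K<\lambda_1$, and let $n_0$ be the dimension of the space of $(K-1)$-jets of functions at $\zeta_*$. These choices remain valid near $X$. So it is enough to show that $X$ itself can be approximated.

Let $\cB$ be a small ball around $\zeta_*$. We have $\|Dh^\ell\|_{C^K}\le C\lambda^\ell$. As in \eqref{eq:Jb}, it follows that $\|f\circ h^\ell\|_{C^K}\le C\lambda^{K\ell}\|f\|_{C^K}$ when the $(K-1)$-jet of $f$ at $\zeta_*$ vanishes. Such functions form a closed invariant subspace of codimension $n_0$ for the operator $f\mapsto f\circ h$. Hence there are $\lambda_2\in(\lambda^K,\lambda_1)$ and a spectral decomposition $C^K(\cB)=E\oplus E'$ such that
\begin{itemize}
\item $\|f\circ h^\ell\|_{C^K}\le C\lambda_2^\ell\|f\|_{C^K}$ for $f\in E'$;
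\item the $(K-1)$-jet at $\zeta_*$ is injective on $E$, so that $\dim E\le n_0$.
\end{itemize}
The jet is also injective at points near $\zeta_*$. So a nonzero element of $E$ cannot vanish on an open set near $\zeta_*$. Fix a large $j$. We can then choose points $\zeta_i'$ one at a time, arbitrarily close to $h^j(\zeta_i)$, so that no nonzero element of $E$ vanishes at all of them.

We realize these jets by a perturbation. On each homoclinic orbit choose a small flow box that meets this orbit in one segment and misses the other homoclinic orbits. Since $\cB$ is small, we can take the boxes outside a neighborhood of $\gamma$ that contains the backward orbits of the base points of $\cB$. In a box, write $X=\partial_t$ in coordinates $(z,t)$. A small perturbation supported in the box can compose the transit with any map $(z,t)\mapsto(g(z),t+s(z))$ that is close to the identity and supported in $z$ near the orbit. Such maps move the jet of a disc transverse to $\RR X$ to any nearby jet. So we can arrange that $h^j(\zeta_i)=\zeta_i'$ for all $i$, without changing $h$ on $\cB$.

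Now write $f\circ h^\ell=e+e'$ with $e\in E$ and $e'\in E'$. Then $\|e\|_{C^K}\le C\max|e(\zeta_i')|$, and so
\[
\|f\circ h^\ell\|_{C^K}\le C\lambda_2^\ell\|f\|_{C^K}+C\max_i|f(h^{\ell+j}(\zeta_i))|,
\]
with $C$ independent of $\ell$. By the chain rule, $\|f\circ\tilde h-f\circ h^\ell\|_{C^K}\le(C\lambda^{K\ell}+o(1))\|f\|_{C^K}$ as $\tilde h\to h^\ell$. Moving the marked points costs $o(1)\|f\|_{C^1}$. For large $\ell$ we obtain \eqref{eq:free} with $\varkappa=\lambda_1^\ell$, and with $\ell+j$ in place of $j$.
\end{proof}

\subsection{From a configuration to the scheme}

Fix an $m$-free configuration. Let $W'$ be a smooth disc in a cross-section, of the same dimension as $W$, that meets the stable manifold $W^s(\gamma)$ transversally at a point $z$. Follow the orbit of $z$ to the section of $\gamma$, and then apply $F^{k\ell}$. By the inclination lemma, we obtain discs $W'_k$ that converge to $W$ in $C^\infty$. For large $k$, the transverse intersection $F^{-j}(z_i)$ of $W$ and $W^s(\gamma)$ continues to a point of $W_k'$. Let $z_{k,i}\in W'$ be its preimage. These points tend to $z$, and we call them the \emph{satellites} of $z$.

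\begin{lemma}\label{le:transport}
Consider an inducing scheme. Suppose that the graph of each $U\in\cU$ meets $W^s(\gamma)$ transversally at a point $z$ such that, for all large $k$ and all $i$, the jet of $W^{ss}(z_{k,i})$ belongs to $\cK_U$. Then the scheme is $m$-nondegenerate.
\end{lemma}

\begin{proof}
Let $f\in C^K(\cJ)$ vanish on $\cK_U$, and suppose that $Df\ne0$ at a point of $\cK_U$. For a suitable word $w$, the function $f\circ h_{U,w}$ vanishes on $\cK_{Uw}$ and has no critical point. So we may assume that $f$ has no critical point.

Identify $\cJ(W'_k)$ with $\cJ(W)$ by graph coordinates. The pullbacks $\tilde h_k:\cJ(W'_{k+1})\to\cJ(W'_k)$ converge to $h^\ell$ on $\cB$. The images of $\cB\subset\cJ(W_k')$ in $\cJ(W')$ shrink to the jet of $W^{ss}(z)$, which lies in $\cK_U$. So, for large $k$, the function $f$ induces $f_k\in C^K(\cB)$ with $f_{k+1}=f_k\circ\tilde h_k$.

By hypothesis, $f_k$ vanishes at points that converge to the $h^j(\zeta_i)$. Thus \eqref{eq:free} gives $\|f_{k+1}\|_{C^K}\le\varkappa\|f_k\|_{C^K}$ for large $k$. On the other hand, $\min\|Df_{k+1}\|\ge\varkappa'\min\|Df_k\|>0$ for a fixed $\varkappa'>\varkappa$. This is a contradiction.
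\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}\label{sec:proofA}

For each $m$, consider the pairs formed by a vector field and one of its configurations with $n\ge n_0$. As in the Kupka--Smale theorem, a configuration is specified by finitely many points and flight times, and it is locally unique by transversality. So the pairs form a second countable space, which is covered by countably many local continuations as in Lemma~\ref{le:dense}. In each of these, freeness fails on a nowhere dense set of vector fields. Let $\cR$ be the complement of all these sets, for all $m$. For $X\in\cR$, every configuration with enough points is $m$-free.

Let $X\in\cR$ have a scheme whose measure is not supported on a periodic orbit, and take $m\ge64L/c$. Take $a_1,a_2$ from Lemma~\ref{le:sep}. Let $\gamma$ and $F$ be the periodic orbit and the Poincar\'e map of $a_1$. For large $l$, the points $z(a_1^\infty,a_2^la_1^\infty)$ are transverse homoclinic points of $\gamma$. Their orbits approach the periodic orbit of $a_2$ as $l\to\infty$, so infinitely many of these orbits are distinct. Hence they contain an $m$-free configuration.

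For $U\in\cU$, let $z$ be the intersection of the graphs of $U$ and $S_{a_1^\infty}$. The satellites of $z$ lie on graphs $S_q$, with $q$ of the form $a_1^ka_2^la_1^\infty$. So their jets are the points $\iota_U(q)\in\cK_U$. Lemma~\ref{le:transport} and Theorem~\ref{thm:criterion} complete the proof.\qed

\section{Construction of the inducing schemes}\label{sec:schemes}

\subsection{Branches}

Let $\Lambda$ be a sectional-hyperbolic set, not necessarily attracting. This includes basic sets. Recall that $X\in E^{cu}$ on $\Lambda$. For a regular point $z\in\Lambda$, write $\cN_z=X(z)^\perp=\cN^u_z\oplus\cN^s_z$, where the summands are the orthogonal projections of $E^{cu}_z$ and $E^s_z$. They are uniformly transverse.

We use Liao's scaled charts $\Theta_z(v)=\exp_z(|X(z)|v)$. In these charts the vector field has length $1$ at the origin and uniformly bounded derivatives. Let $z'=X_t(z)$, with $t$ in a bounded range. Then the Poincar\'e map from $\Theta_z(\cN_z)$ to $\Theta_{z'}(\cN_{z'})$ and its flight time are defined on a ball of uniform radius, and are bounded in every $C^k$. The derivative of this map at the origin is the orthogonal projection of $DX_t$, multiplied by $|X(z)|/|X(z')|$. It preserves the splitting.

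Let $\lambda^s$ be the norm of this derivative on $\cN^s$, and $\lambda^u$ the norm of its inverse on $\cN^u$. There is $T$ such that, for $t\in[T,2T]$,
\begin{equation}\label{eq:rates}
\lambda^s\le\frac14,\qquad\lambda^s\lambda^u\le\frac14,\qquad\lambda^u\le\frac{|X(z')|^2}{16\,|X(z)|^2}.
\end{equation}
The first two bounds follow from domination. The third is the expansion of area in the planes of $E^{cu}$ that contain $X$.

Let $f=X_t$ with $t\in[T,2T]$. Call the segment $(z,n)$ \emph{$\delta$-good} if $|X(f^jz)|\ge\delta2^{j-n}$ for $0\le j\le n$. Put
\[
\cG_\delta=\{z\in\Lambda:|X(f^{-k}z)|\ge\delta2^{-k}\text{ for all }k\ge0\}.
\]

\begin{lemma}\label{le:branch}
For each $\delta>0$, the following holds for all small $\rho>0$.
\begin{enumerate}
\item Let $z_0\in\Lambda$ with $|X(z_0)|\ge\delta$, and let $\Sigma=\Theta_{z_0}(\rho I^u\times\rho I^s)$. Let $(z,n)$ be $\delta$-good, with $z\in\Lambda\cap\frac12\Sigma$, $n$ large, and $f^nz$ close to $z_0$. Then this segment follows a branch of length $nt$, whose flight time is $nt+O(\rho)$. These branches satisfy (1) and (2) of Definition~\ref{def:scheme}, with $c_0=(\log2)/(8T)$.
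\item Each $z\in\cG_\delta$ is the center of an unstable disc in $\Theta_z(\cN_z)$. This disc is a graph of radius $\rho$ over $\cN^u_z$, tangent to $\cN^u_z$ and bounded in every $C^k$. Its $k$-th preimage in the charts has diameter $O(2^{-k})$.
\end{enumerate}
The numbers $T$ and $\rho$ can be chosen uniformly for nearby vector fields.
\end{lemma}

\begin{proof}
Write the chart maps along the segment as $v_{j+1}=D_jv_j+R_j(v_j)$, with $R_j(0)=0$ and $DR_j(0)=0$. Put $D_{i,j}=D_{j-1}\cdots D_i$. An orbit with $v_0^s=y$ and $v_n^u=x$ is a solution of
\[
v^s_j=D_{0,j}y+\sum_{i<j}D_{i+1,j}R^s_i(v_i),\qquad
v^u_j=D_{j,n}^{-1}x-\sum_{i\ge j}D_{j,i+1}^{-1}R^u_i(v_i).
\]
By \eqref{eq:rates} and goodness, the weights
\[
w^s_j=\prod_{i<j}2\lambda_i^s,\qquad w^u_j=\prod_{j\le i<n}2\lambda_i^u
\]
satisfy $w^s_j\le2^{-j}$ and $w^u_j\le C\delta^{-2}2^{j-n}$. Consecutive weights are comparable. Let $w$ be any of $w^s$, $w^u$ and $w^s+w^u$. If $|R_i|\le w_{i+1}$ for all $i$, then both sums above are $O(w_j)$. Indeed, by the second bound in \eqref{eq:rates}, they are dominated by geometric series of ratio $\frac12$.

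We apply the implicit function theorem in the norm $\sup|v_j|/(w^s_j+w^u_j)$. It gives a solution for $(x,y)$ in a ball of uniform radius, with $\|v_j\|_{C^k}\le C_k(w_j^s+w_j^u)$. The linearized equation then gives
\begin{equation}\label{eq:dv}
\|\partial_xv_j\|\le Cw^u_j,\qquad\|\partial_yv_j\|\le Cw^s_j .
\end{equation}
Also $\partial_yv_0^u$ and $\partial_xv_n^s$ vanish at the origin.

The weights are summable, so the total flight time minus $nt$ is bounded in every $C^k$. By \eqref{eq:dv}, it is within $C\sum_j\min(w^s_j,w^u_j)=O(2^{-n/2})$ of a function of $x$ plus a function of $y$. So, up to $O(2^{-n/3})$ in $C^2$, the initial point depends only on $y$, the final point depends only on $x$, and the flight time splits as such a sum.

This description survives the projection of both ends to $\Sigma$ along the flow. The projections are bounded in every $C^k$, and their derivatives are close to the identity when $\rho$ is small. So the cross form exists on $\Sigma$, with $\|D(A_a,B_a)\|$ as small as we wish, and (1) follows. For (2), take $y=0$ on the segments $(f^{-n}z,n)$ and pass to the limit as $n\to\infty$.
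\end{proof}

Since $\log|X|$ is Lipschitz along orbits, there is $c_1>0$ with the following property:
\begin{equation}\label{eq:slow}
\begin{gathered}
\text{if $|X(f^{-k}z)|<\delta2^{-k}$, then $|X(f^{-j}z)|\le\delta2^{-k/2}$}\\
\text{for at least $c_1(k+1)$ values of $j\in[0,k]$.}
\end{gathered}
\end{equation}
By the maximal ergodic theorem, every invariant probability $\nu$ on $\Lambda$ therefore satisfies
\begin{equation}\label{eq:maximal}
\nu(\cG_\delta)\ge1-c_1^{-1}\nu\{|X|\le\delta\}.
\end{equation}

\subsection{Constant weights with exponential tail}

\begin{lemma}\label{le:removal}
Let $(Y,\mathfrak m)$ be a finite measure space and $\chi\ge0$ a bounded function on $Y$. For each $k\ge1$, suppose we are given an at most countable family of disjoint sets $Y_a$, said to be of generation $k$, and functions $0\le\beta_a\le1_{Y_a}$. Assume that there are $C$, $\lambda<1$ and $\theta>0$ such that
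\begin{enumerate}
\item if $a$ has generation $k$, then $\osc_{Y_a}\chi\le C\lambda^k$;
\item if $a$ has generation $k$, $a'$ has generation $j\le k-C$, and $\beta_{a'}$ does not vanish identically on $Y_a$, then $Y_a\subset Y_{a'}$ and $\osc_{Y_a}\beta_{a'}\le C\lambda^{k-j}$;
\item on $\{\chi>0\}$, the sum of the $\beta_a$ of generation at most $n$ is at least $\theta n$, outside a set of measure at most $Ce^{-\theta n}$.
\end{enumerate}
Then $\chi=\sum c_a\beta_a$ almost everywhere, for some $c_a\ge0$. The total integral of the terms of generation greater than $n$ is exponentially small in $n$.
\end{lemma}

\begin{proof}
Take $\eps$ small and then $k_0$ large. Put $\chi_{k_0}=\chi$ and
\[
\chi_{k+1}=\chi_k-\sum_{a\text{ of generation }k}c_a\beta_a,\qquad c_a=\eps\inf_{Y_a}\chi_k .
\]
Then $(1-\eps)\chi_k\le\chi_{k+1}\le\chi_k$. Let $a$ have generation $k$. The function removed at a step $j<k$ oscillates on $Y_a$ by at most $C\eps\lambda^{k-j}\sup_{Y_a}\chi_j$. This follows from (2) when $k-j$ is large, and it is trivial otherwise. Since $\chi_j\le(1-\eps)^{j-k}\chi_k$, summation gives
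\[
\osc_{Y_a}\chi_k\le C\lambda^k+C\eps\sup_{Y_a}\chi_k .
\]
Suppose that $x\in Y_a$ and $\chi(x)\ge\lambda^{k/2}$. Then $\chi_k(x)\ge(1-\eps)^k\lambda^{k/2}$, so the right side is at most $\frac12\sup_{Y_a}\chi_k$. Consequently
\[
\chi_{k+1}(x)\le\big(1-\tfrac\eps2\beta_a(x)\big)\chi_k(x).
\]
If $\chi(x)\ge\lambda^{\theta n/4}$, this applies to all $k\ge\theta n/2$. For such $x$ outside the exceptional set in (3), we get $\chi_{n+1}(x)\le Ce^{-\eps\theta n/4}$. Hence $\int\chi_n\,d\mathfrak m$ decays exponentially.
\end{proof}

\subsection{Physical measures}

Now let $\Lambda$ be a sectional-hyperbolic attracting set. We use the following known results.

\begin{itemize}
\item[(P1)] There are finitely many ergodic physical measures on $\Lambda$, and they give no mass to the singularities. Their convex combinations are exactly the invariant probabilities with $h_\nu(X_1)=\int\log|\det DX_1|_{E^{cu}}|\,d\nu$ \cite{LeYa,Ar}. Their conditional measures on unstable manifolds are equivalent to Lebesgue measure \cite{LY}.
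\item[(P2)] If $Y_n\to X$, then every limit of physical measures of $Y_n$ in the trapping region is a convex combination of physical measures of $X$ \cite{Ar}.
\item[(P3)] The strong stable discs form an invariant topological foliation of a neighborhood of $\Lambda$ \cite{AM17}. Its local holonomies between discs of $\Lambda$ tangent to $E^{cu}$ are H\"older and absolutely continuous, with H\"older Jacobians bounded away from zero. The constants are uniform for discs of bounded geometry \cite{BP,PSW}; see also \cite[Section~6]{AM19}.
\item[(P4)] The metric entropy of a $C^\infty$ diffeomorphism is upper semicontinuous \cite{Ne}.
\end{itemize}
By a \emph{stable leaf} in a cross-section we mean the projection of a strong stable disc along the flow.

\begin{proposition}\label{pr:scheme}
Every ergodic physical measure $\mu$ on $\Lambda$ is carried by an inducing scheme with rate $c_0=(\log2)/(8T)$. The graphs $S_q$ are stable leaves. They are dense in an open set $O\subset\Sigma$ that is a union of stable leaves and meets $\supp\mu$.
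\end{proposition}

We prove this in two steps. Choose $t\in[T,2T]$ so that $\mu$ is ergodic for $f=X_t$; this excludes only countably many values. By \eqref{eq:maximal} there is $\delta$ with $\mu(\cG_{2\delta})>0$. Let $z_0$ be a typical point of $\mu|_{\cG_{2\delta}}$. Let $\Sigma$ and the unstable disc $W_0\subset\Sigma$ of $z_0$ be given by Lemma~\ref{le:branch}. By (P1), $W_0$ is contained in $\supp\mu$, and Lebesgue almost every point of $W_0$ is in the basin of $\mu$.

\subsubsection{Frequent returns}

Let $B$ be a small open neighborhood of $z_0$. Call $k$ a \emph{return} of $z\in W_0$ if $(z,k)$ is $\delta$-good and $f^kz\in B$.

\begin{lemma}\label{le:returns}
There is $\theta>0$ such that the points of $W_0$ with fewer than $\theta n$ returns in $[0,n]$ form a set of exponentially small Lebesgue measure.
\end{lemma}

\begin{proof}
We use the pressure approach to large deviations, as in \cite{Y90}. Let $\phi=-\log|\det Df|_{E^{cu}}|$, and let $P$ denote the pressure of $f$ on $\supp\mu$. By Ruelle's inequality and (P1), $P(\phi)=0$.

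No other ergodic physical measure $\mu'$ is supported in $\supp\mu$. Otherwise the images of $W_0$ would come arbitrarily close to the center of a typical unstable disc of $\mu'$. By (P3), a subset of $W_0$ of positive measure would then lie in the basin of $\mu'$. So, by (P1), every equilibrium state of $\phi$ on $\supp\mu$ has flow average $\mu$. Since $\mu$ is ergodic for $f$, it is the only equilibrium state. With (P4), this gives $P(\phi+s\vfi)=s\int\vfi\,d\mu+o(s)$ for every continuous $\vfi$.

Thicken $W_0$ slightly along the flow, to a disc tangent to $E^{cu}$. By domination, the part of this disc in an $(n,\eps)$-Bowen ball is mapped by $f^n$ into a Lipschitz graph over a small ball of $E^{cu}$. So its measure is at most $C\exp(S_n\phi+n\,o_\eps(1))$, where $S_n$ denotes the Birkhoff sum at the center. Summing over a maximal separated set, we obtain
\[
\limsup_{n\to\infty}\frac1n\log\int_{W_0}e^{sS_n\vfi}\le P(\phi+s\vfi).
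\]
By Chebyshev's inequality, the empirical measure at time $n$ lies in any given neighborhood of $\mu$, outside an exponentially small subset of $W_0$.

Let $3\theta=\mu(B\cap\cG_{2\delta})>0$. For each $k_1$, the open set
\[
\{z\in B:|X(f^{-k}z)|>\delta2^{-k}\text{ for }0\le k\le k_1\}
\]
has measure at least $3\theta$. So it is visited at least $2\theta n$ times, outside an exponentially small set. By \eqref{eq:slow} and the maximal inequality on $\mathbb Z$, the number of these visits that are not returns is at most $c_1^{-1}$ times the number of visits to the closed set $\{|X|\le\delta2^{-k_1/2}\}$. The measure of this set tends to zero as $k_1\to\infty$. For large $k_1$, at most $\theta n$ visits are lost.
\end{proof}

\subsubsection{The weights}

For large $k$, the branches of generation $k$ are those given by Lemma~\ref{le:branch} at the points of $W_0\cap\frac12\Sigma$ for which $k$ is a return. We identify $W_0$ with $Y=I^u$, with Lebesgue measure. A branch $a$ maps a set $Y_a\subset W_0$ onto a full graph over $I^u$. Let $\phi_a:I^u\to Y_a$ be the inverse map.

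If two sets $Y_a$ of the same generation meet, then the flight times at a common point differ by $O(\rho)$, and so they are equal. The two cross forms then agree on an open and closed subset of $\Sigma$, and the branches coincide. So distinct branches of one generation have disjoint sets $Y_a$.

Let $H_a$ be the stable holonomy from $W_0$ to the image graph. It moves the $x$-coordinate by less than $\frac18$. The map $g_a=\phi_a\circ H_a$ describes the pullback of stable leaves along $a$. Let $\chi$ be the probability density proportional to $(\frac12-|x|)^+$. Let $\beta_a$ be the density of $(g_a)_*(\chi\,dx)$, divided by its supremum.

Let $a$ have generation $k$. By \eqref{eq:dv}, the map $f^j\circ\phi_a$ has derivative $O(2^{j-k})$ for $0\le j\le k$. This gives hypothesis (1) of Lemma~\ref{le:removal}. Since $E^{cu}$ is H\"older, it also shows that $\log|\det D\phi_a|$ has a uniform H\"older constant. By (P3), the functions $\beta_a\circ\phi_a$ are therefore uniformly H\"older. They are supported in $\frac58I^u$ and uniformly bounded below on $\frac14I^u$.

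If $a'$ has generation $j\le k$, then $\phi_{a'}^{-1}\circ\phi_a$ has derivative $O(2^{j-k})$ wherever it is defined. This gives hypothesis (2). A point of $W_0\cap\frac12\Sigma$ with a large return $k$ lies in $\phi_a(\frac14I^u)$ for some $a$ of generation $k$. So Lemma~\ref{le:returns} gives hypothesis (3). We conclude that
\[
\chi\,dx=\sum_a\pi_a\,(g_a)_*(\chi\,dx),
\]
with weights that have an exponential tail.

The branches with $\pi_a>0$ form an inducing scheme. Its graphs $S_q$ are limits of stable leaves, so they are stable leaves. Iterating the last identity, we see that $S_q\cap W_0$ has law $\chi\,dx$. Hence almost every $z(p,q)$ is in the basin of $\mu$, and the ergodic measure carried by the scheme is $\mu$. We take for $O$ the union of the stable leaves through $\{\chi>0\}$. This proves Proposition~\ref{pr:scheme}.\qed

\subsection{Proof of Theorem~\ref{thm:B}}

Let $X\in\cV\cap\cR$. We show that the conclusion holds in a whole neighborhood of $X$, which is enough. The constants $L$ and $c_0$ are uniform near $X$, so we can fix one $m\ge64L/c$ for all nearby vector fields.

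We first record a sufficient condition. Suppose that $\gamma\subset\Lambda$ has an $m$-free configuration and that $W^s(\gamma)$ accumulates on every point of $\supp\mu$. Then $W^s(\gamma)$ contains a stable leaf in $O$. This leaf crosses the graph of each $U\in\cU$ at a point whose satellites eventually lie in $O$. The strong stable discs through points of $O$ are, up to the flow, limits of those of the scheme. The convergence holds in every $C^k$, by the uniform bounds. So the jets at the satellites belong to $\cK_U$. By Lemma~\ref{le:transport} and Theorem~\ref{thm:criterion}, $\mu$ has exponential decay of correlations.

Now let $Y_n\to X$, and let $\mu_n$ be an ergodic physical measure of $Y_n$. It is enough to verify this condition along a subsequence. By (P2), we may assume that $\mu_n$ converges to a convex combination $\nu$ of physical measures of $X$. Let $\cG^n_\delta$ be the set $\cG_\delta$ for the time-$T$ map of $Y_n$. Since $\nu$ gives no mass to the singularities, \eqref{eq:maximal} provides $\delta$ such that $\mu_n(\cG^n_\delta)\ge\frac12$ for large $n$.

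Along a subsequence, the restrictions $\mu_n|_{\cG^n_\delta}$ converge to a nonzero measure bounded by $\nu$. Let $z$ be a point of its support. Then $z\in\supp\mu$ for some ergodic physical measure $\mu$ of $X$. Apply Section~\ref{sec:proofA} to the scheme of $\mu$. We obtain a periodic orbit $\gamma$ with an $m$-free configuration. Its stable manifold is dense in $\supp\mu$, because the futures that end in $a_1^\infty$ are dense.

So $W^s(\gamma)$ contains a strong stable disc of uniform size centered as close to $z$ as we wish. For large $n$, this disc persists in the stable manifold of the continuation $\gamma_n$, and the configuration remains $m$-free. By Lemma~\ref{le:branch}(2), $W^s(\gamma_n)$ then meets the unstable disc of every point of $\cG^n_\delta$ in a fixed neighborhood of $z$. These points have positive $\mu_n$-measure, so $\mu_n$-almost every orbit visits them at arbitrarily large times. Pulling the intersections back, we see that $W^s(\gamma_n)$ accumulates on $\mu_n$-almost every point. It therefore accumulates on all of $\supp\mu_n$.\qed

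\subsection{Proof of Theorem~\ref{thm:C}}

Fix $m$ as above. A periodic orbit $\gamma\subset\Lambda$ has infinitely many transverse homoclinic orbits in $\Lambda$. By Lemma~\ref{le:dense}, a configuration formed by enough of them is $m$-free on an open and dense subset of a neighborhood of $X$. Take a vector field in this subset, and the equilibrium state $\mu$ of a H\"older potential. We keep the notation $X,\Lambda,\gamma$. For small $\delta$, all segments in $\Lambda$ are $\delta$-good.

By \cite{Bo,BR}, a Markov partition represents $\Lambda$ as a factor of a suspension over an irreducible subshift of finite type, and $\mu$ as the image of the suspension of a Gibbs measure. Take $\Sigma$ as in Lemma~\ref{le:branch}, centered at an interior point $z_0$ of a rectangle. Let $\omega$ be a long central block, in positions $[-l,l]$, of the itinerary of $z_0$. The points of the cylinder of $\omega$ project along the flow to a set $\Lambda_\omega\subset\Sigma$ very close to $z_0$. This set has nonempty interior in $\Lambda\cap\Sigma$.

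Let $Y$ be the set of admissible sequences, indexed by $[-l,\infty)$, that begin with $\omega$. Let $\mathfrak m$ be the normalized Gibbs measure on $Y$, and let $\chi=1$. For large $k$, a letter $a$ of generation $k$ is an admissible block, in positions $[-l,k+l]$, that begins and ends with $\omega$. Let $Y_a$ be its cylinder, and let $g_a:Y\to Y_a$ be the inverse of the $k$-th power of the shift. Let $\beta_a$ be the density of $(g_a)_*\mathfrak m$, divided by its supremum.

The Gibbs measure has a H\"older Jacobian. So $\beta_a$ is uniformly bounded below on $Y_a$, and hypothesis (2) of Lemma~\ref{le:removal} holds. Hypothesis (3) is the large deviation bound for visits to a cylinder \cite{Y90}. Hence $\mathfrak m=\sum\pi_a(g_a)_*\mathfrak m$, with an exponential tail.

For each letter with $\pi_a>0$, choose an orbit segment with this itinerary. Divide it into equal steps of duration in $[T,2T]$, and take the branch given by Lemma~\ref{le:branch}. This defines an inducing scheme. The orbit of $z(p,q)$ stays $O(\rho)$-close, up to reparametrization, to the orbit of $\Lambda$ with the concatenated itinerary. By local maximality and expansiveness the two orbits coincide. The forward itinerary has law $\mathfrak m$, so almost every $z(p,q)$ is in the basin of $\mu$, and the scheme carries $\mu$. Moreover the graphs $S_q$ are dense among the stable leaves through $\Lambda_\omega$.

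Since $W^s(\gamma)$ is dense in $\Lambda$, it contains a stable leaf through the interior of $\Lambda_\omega$. This leaf meets the graph of each $U\in\cU$ at a point $z\in\Lambda$. The orbits of the satellites of $z$ stay near $\Lambda$, so the satellites belong to $\Lambda$. By the local product structure, their stable leaves eventually meet $\Lambda_\omega$. So their jets belong to $\cK_U$. Lemma~\ref{le:transport} and Theorem~\ref{thm:criterion} complete the proof.\qed

\begin{thebibliography}{99}

\bibitem{ABV} J.~F. Alves, C.~Bonatti and M.~Viana. SRB measures for partially hyperbolic systems whose central direction is mostly expanding. \emph{Invent. Math.} 140 (2000).

\bibitem{Ar} V.~Ara\'ujo. Finitely many physical measures for sectional-hyperbolic attracting sets and statistical stability. \emph{Ergodic Theory Dynam. Systems} 41 (2021).

\bibitem{ABuV} V.~Ara\'ujo, O.~Butterley and P.~Varandas. Open sets of Axiom A flows with exponentially mixing attractors. \emph{Proc. Amer. Math. Soc.} 144 (2016).

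\bibitem{AM16} V.~Ara\'ujo and I.~Melbourne. Exponential decay of correlations for nonuniformly hyperbolic flows with a $C^{1+\alpha}$ stable foliation, including the classical Lorenz attractor. \emph{Ann. Henri Poincar\'e} 17 (2016).

\bibitem{AM17} V.~Ara\'ujo and I.~Melbourne. Existence and smoothness of the stable foliation for sectional hyperbolic attractors. \emph{Bull. Lond. Math. Soc.} 49 (2017).

\bibitem{AM19} V.~Ara\'ujo and I.~Melbourne. Mixing properties and statistical limit theorems for singular hyperbolic flows without a smooth stable foliation. \emph{Adv. Math.} 349 (2019).

\bibitem{AT} V.~Ara\'ujo and E.~Trindade. Robust exponential mixing and convergence to equilibrium for singular-hyperbolic attracting sets. arXiv:2012.13183.

\bibitem{AV} V.~Ara\'ujo and P.~Varandas. Robust exponential decay of correlations for singular-flows. \emph{Comm. Math. Phys.} 311 (2012).

\bibitem{Bo} R.~Bowen. Symbolic dynamics for hyperbolic flows. \emph{Amer. J. Math.} 95 (1973).

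\bibitem{BR} R.~Bowen and D.~Ruelle. The ergodic theory of Axiom A flows. \emph{Invent. Math.} 29 (1975).

\bibitem{BP} M.~Brin and Ya.~Pesin. Partially hyperbolic dynamical systems. \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 38 (1974).

\bibitem{BW} O.~Butterley and K.~War. Open sets of exponentially mixing Anosov flows. \emph{J. Eur. Math. Soc.} 22 (2020).

\bibitem{Ch} N.~Chernov. Markov approximations and decay of correlations for Anosov flows. \emph{Ann. of Math.} 147 (1998).

\bibitem{D1} D.~Dolgopyat. On decay of correlations in Anosov flows. \emph{Ann. of Math.} 147 (1998).

\bibitem{D2} D.~Dolgopyat. Prevalence of rapid mixing II: topological prevalence. \emph{Ergodic Theory Dynam. Systems} 20 (2000).

\bibitem{DJ} S.~Dyatlov and L.~Jin. Dolgopyat's method and the fractal uncertainty principle. \emph{Anal. PDE} 11 (2018).

\bibitem{FMT} M.~Field, I.~Melbourne and A.~T\"or\"ok. Stability of mixing and rapid mixing for hyperbolic flows. \emph{Ann. of Math.} 166 (2007).

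\bibitem{Go} S.~Gou\"ezel. Decay of correlations for nonuniformly expanding systems. \emph{Bull. Soc. Math. France} 134 (2006).

\bibitem{Kh} O.~Khalil. Exponential mixing via additive combinatorics. arXiv:2305.00527.

\bibitem{Ko} A.~Korepanov. Rates in almost sure invariance principle for dynamical systems with some hyperbolicity. \emph{Comm. Math. Phys.} 363 (2018).

\bibitem{LY} F.~Ledrappier and L.-S. Young. The metric entropy of diffeomorphisms I. \emph{Ann. of Math.} 122 (1985).

\bibitem{LeYa} R.~Leplaideur and D.~Yang. SRB measures for higher dimensional singular partially hyperbolic attractors. \emph{Ann. Inst. Fourier} 67 (2017).

\bibitem{LL} M.~Li and X.~Liu. Thermodynamic formalism for singular flows. arXiv:2604.26936.

\bibitem{Li} C.~Liverani. On contact Anosov flows. \emph{Ann. of Math.} 159 (2004).

\bibitem{Me} I.~Melbourne. Rapid decay of correlations for nonuniformly hyperbolic flows. \emph{Trans. Amer. Math. Soc.} 359 (2007).

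\bibitem{Ne} S.~Newhouse. Continuity properties of entropy. \emph{Ann. of Math.} 129 (1989).

\bibitem{PSS} Y.~Peres, W.~Schlag and B.~Solomyak. Sixty years of Bernoulli convolutions. In \emph{Fractal geometry and stochastics II}, Birkh\"auser, 2000.

\bibitem{Po} M.~Pollicott. On the rate of mixing of Axiom A flows. \emph{Invent. Math.} 81 (1985).

\bibitem{PSW} C.~Pugh, M.~Shub and A.~Wilkinson. H\"older foliations. \emph{Duke Math. J.} 86 (1997).

\bibitem{Ru} D.~Ruelle. Flots qui ne m\'elangent pas exponentiellement. \emph{C. R. Acad. Sci. Paris} 296 (1983).

\bibitem{Ts} M.~Tsujii. Exponential mixing for generic volume-preserving Anosov flows in dimension three. \emph{J. Math. Soc. Japan} 70 (2018).

\bibitem{TZ} M.~Tsujii and Z.~Zhang. Smooth mixing Anosov flows in dimension three are exponentially mixing. \emph{Ann. of Math.} 197 (2023).

\bibitem{Y90} L.-S. Young. Some large deviation results for dynamical systems. \emph{Trans. Amer. Math. Soc.} 318 (1990).

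\bibitem{Y98} L.-S. Young. Statistical properties of dynamical systems with some hyperbolicity. \emph{Ann. of Math.} 147 (1998).

\end{thebibliography}

\end{document}
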